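\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\def\C{\mathbb{C}}\def\R{\mathbb{R}}\def\N{\mathbb{N}}\def\Z{\mathbb{Z}}\def\Q{\mathbb{Q}}
\def\G{\mathbf{G}}\def\cP{\mathcal{P}}\def\cC{\mathcal{C}}\def\cA{\mathcal{A}}\def\cN{\mathcal{N}}\def\cK{\mathcal{K}}
\def\Fix{\operatorname{Fix}}
\def\su{\mathsf{u}}\def\sv{\mathsf{v}}\def\sC{\mathsf{c}}\def\sa{\mathsf{a}}\def\sB{\mathsf{b}}
\def\sz{\mathsf{z}}\def\sX{\mathsf{X}}\def\sY{\mathsf{Y}}\def\sE{\mathsf{E}}\def\sT{\mathsf{T}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thm1}{Theorem}
\newtheorem{cor1}[thm1]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title[The Baum-Connes conjecture in real rank two]{Cusps and the Baum-Connes conjecture for lattices of real rank two}
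\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Baum-Connes conjecture for all lattices, and all subgroups of lattices, in simple Lie groups of real rank two that are not of type $G_2$. This covers $SL(3,\Z)$, the Siegel modular group $Sp(4,\Z)$, and the orthogonal and unitary modular groups of signature $(n,2)$, which have strong property (T) and fail to have rapid decay. We show that the long products responsible for the failure of rapid decay travel along cusps. Their contribution to $K$-theory is then removed in finitely many steps, using the conjecture with coefficients in real rank one.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected simple Lie group with finite center and $\Gamma\subseteq G$ a discrete subgroup. The Baum-Connes conjecture \cite{bch} states that the assembly map
$$\mu:K_*^\Gamma(\underline{E}\Gamma)\to K_*(C^*_r(\Gamma))$$
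is an isomorphism. It is false for general discrete groups \cite{openai}. For our $\Gamma$, injectivity is due to Kasparov \cite{kasparov}, and the problem is surjectivity. In real rank one the conjecture holds even with coefficients. This follows from Higson-Kasparov \cite{hk} for $SO(n,1)$ and $SU(n,1)$, and for $Sp(n,1)$ from Julg's program \cite{julg}, whose last two steps were supplied by Julg-Nishikawa \cite{jn} and Gimperlein-Goffeng \cite{gg}. In this paper we pass to real rank two.

In higher rank, the known results concern cocompact lattices. Lafforgue \cite{laffRD,laff} treated those in $SL(3,\R)$ and $SL(3,\C)$, and Ma-Tiwari-Yu \cite{mty} recently treated all of them. Both proofs bound the reduced norm of a function by its $\ell^2$-norm, up to a subexponential factor. Such a bound fails for non-uniform lattices of higher rank, since they contain solvable subgroups of exponential growth. Julg's method does not apply either, because of strong property (T) \cite{laffT,laffobs,dls}. The case of $SL(3,\Z)$ is listed as open in \cite{gg} and \cite{valette}.

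\subsection{The conjecture in real rank two}
Our main result is the following.

\begin{thm1}
\label{main}
Let $G$ be a connected simple Lie group of real rank two with finite center, not of type $G_2$. If $\Gamma$ is a subgroup of a lattice in $G$, then $\mu:K_*^\Gamma(\underline{E}\Gamma)\to K_*(C^*_r(\Gamma))$ is an isomorphism.
\end{thm1}

The standard consequences of surjectivity \cite{bch,valette} give the next statement.

\begin{cor1}
If $\Gamma$ is as in Theorem \ref{main} and torsion-free, the canonical trace takes integer values on $K_0(C^*_r(\Gamma))$, and the only idempotents in $C^*_r(\Gamma)$ are $0$ and $1$.
\end{cor1}

Theorem \ref{main} is deduced in Section \ref{secmain} from a reduction to the cusps. By a cusp of a $\Q$-group we mean a maximal proper parabolic $\Q$-subgroup.

\begin{thm1}
\label{reduction}
Let $\G$ be a connected, adjoint, $\Q$-simple group whose symmetric space is irreducible of rank two and not of type $G_2$. Let $\Gamma\to\G(\Z)$ be a homomorphism with finite kernel. If the stabilizer in $\Gamma$ of every cusp satisfies the Baum-Connes conjecture with coefficients, then $\Gamma$ satisfies the Baum-Connes conjecture.
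\end{thm1}

The stabilizers are extensions of groups of real rank at most one by amenable groups, so this is where the rank one theory enters. The results of \cite{julg,jn,gg} are needed only when $G$ is locally isomorphic to $Sp(n,2)$ with $n\geq3$.

\begin{remark}
We do not obtain the conjecture with arbitrary coefficients, nor any result in real rank $\geq3$. Rank two is used throughout Section \ref{secpaths}. Type $G_2$ is excluded only because of the last paragraph in the proof of Proposition \ref{two}.
\end{remark}

\subsection{The method of proof}
Lafforgue \cite{laff} computed the $K$-theory of the completion of $\C[\Gamma]$ in the norm $\||f|\|$, the reduced norm of the pointwise absolute value. An element $u\in\C[\Gamma]$ that is invertible in $C^*_r(\Gamma)$ need not be invertible in this completion. If $c=1-uv$ is the error of an approximate inverse, then $c^j$ decays in the reduced norm, while $|c^j|$ may grow exponentially. We lower this growth rate by a fixed amount at a time. This is in the spirit of Bost's Oka principle \cite{bost}, which Lafforgue \cite{laffobs} proposed as a way around strong property (T). Our deformation is not given by Schur multipliers: it is a nonlinear function of $u$ and $v$.

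Expand $c^j$ as a sum over paths in $\Gamma$. In Section \ref{secpaths} we show that the paths which dominate the growth stay near a cusp for a long time. The counting argument there is a version of \cite[Lemma 2.2]{mty}. Retractions in buildings were used to study convolution norms by Ramagge-Robertson-Steger \cite{rrs}, and our topological argument is related to the covering arguments for flats in \cite{tw}. In Section \ref{seclist} we show that the cusp, as seen from the path, belongs to a short list. Testing for membership in that list costs very little in the reduced norm. In Section \ref{secK} we use the test to move the top layer of growth into the stabilizers of the cusps.

\section{Background and notations}
\label{secback}

Until Section \ref{secmain}, $\G\subseteq SL_n$ and $\Gamma$ are as in Theorem \ref{reduction}. We suppress the homomorphism $\Gamma\to\G(\Z)$; its kernel only affects constants. The Weyl group of the symmetric space $X$ of $\G(\R)$ is dihedral of order $2m$, with $m\in\{3,4\}$. We fix $o\in X$ and write $|g|=d(o,go)$ and $B_R=\{g\in\Gamma:|g|\leq R\}$. For every ball of radius $r$ in $X$, at most $Ce^{Cr}$ elements $g\in\Gamma$ have $go$ in that ball. Here and below, $C$ and $c$ are positive constants depending only on $\Gamma$ and on the parameter $\tau$ of Section \ref{secpaths}.

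\subsection{Cusps and heights}
We view $X$ as a totally geodesic family of Euclidean structures on $\R^n$, and write $\|\cdot\|_p$ for the operator norm defined by $p\in X$. Its logarithm is Lipschitz in $p$. Non-zero integer matrices have norm at least $c$ at the points of $\Gamma o$. Moreover,
\begin{equation}
\label{zass}
\text{the elements $\gamma\in\Gamma$ with $\|\gamma-1\|_p<1/n$ generate a unipotent group.}
\end{equation}
Indeed, every product of the matrices $\gamma-1$ has integer trace of modulus less than one, so these matrices generate a nilpotent algebra.

Let $S$ be the set of cusps, and write $P_v$ for the subgroup corresponding to $v\in S$. The Tits building $\Delta$ of $\G$ over $\Q$ has vertex set $S$. It is empty, discrete, or a generalized $m$-gon, according as the $\Q$-rank is $0$, $1$ or $2$. In $\Q$-rank one, distinct cusps are opposite.

Let $h_p(v)$ be the logarithm of the covolume of $\operatorname{Lie}R_u(P_v)\cap M_n(\Z)$ for the Hilbert-Schmidt norm at $p$. Up to a positive factor and an additive constant, $p\mapsto h_p(v)$ is a Busemann function, so it is convex and Lipschitz. We call $h(v):=h_o(v)$ the \emph{height} of $v$, and $x^{-1}v$ the \emph{view} of $v$ from $x\in\Gamma$. Then $h_{xo}(v)=h(x^{-1}v)\geq-C$, and at most $Ce^{CL}$ cusps have height at most $L$.

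\begin{lemma}
\label{heights}
Let $U\subseteq\G(\Q)$ be a non-trivial unipotent group, $L\geq1$, and $\gamma\in B_L$ a non-trivial unipotent element.
\begin{enumerate}
\item The fixed set $\Fix(U)\subseteq\Delta$ is a tree of diameter at most $2m$ that contains a chamber.
\item If $U$ is generated by two elements of $B_L$, then $\Fix(U)$ has a vertex of height at most $CL$.
\item If $\gamma$ fixes two opposite cusps, one of which is $v$, then the $\Q$-rank is two and $\gamma$ fixes exactly one neighbor of $v$. If $h(v)\leq L$, this neighbor has height at most $CL$.
\item If two vertices of $\Fix(\gamma)$ have height at most $L$, then all vertices between them in this tree have height at most $CL$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Borel-Tits \cite{bt}, repeatedly taking the unipotent radical of the normalizer leads from $U$ to the unipotent radical of a parabolic $\Q$-subgroup $P(U)$, with $U\subseteq R_u(P(U))$. So $U$ lies in the unipotent radical of a chamber, and it fixes no chamber opposite to that one. Every fixed point is therefore joined to the center of this chamber by a unique shortest path, which is fixed. This gives (1).

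Define the height of any rational subspace of $M_n(\Q)$ as above. By Cramer's rule, sums, intersections, products, normalizers, and kernels of the trace form increase heights at most linearly. The same then holds for unipotent radicals: the radical of an algebraic Lie algebra $\mathfrak h$ in this sense is the intersection of $\mathfrak h$ with the kernel of the trace form on the associative algebra generated by $\mathfrak h$. It also holds for the passage from a chamber to its vertices, which is a morphism of projective varieties. This gives (2).

In (3), $\gamma$ lies in a Levi subgroup of $P_v$, so this Levi subgroup has semisimple $\Q$-rank one. Hence $\gamma$ fixes exactly one edge at $v$, namely $P(\langle\gamma,R_u(P_v)\rangle)$. For (4), let $v\neq v'$ be the two vertices. The first edge from $v$ towards $v'$ is given by (3) if they are opposite, and is $(P_v\cap P_{v'})R_u(P_v)$ otherwise. Now repeat, at most $2m$ times.
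\end{proof}

\subsection{Asymptotic cones}
\label{cones}
For a sequence $R\to\infty$ and arbitrary base points, the ultralimit of $(X,d/R)$ is a two-dimensional Euclidean building, and ultralimits of maximal flats are apartments \cite{kl}. We call it the \emph{cone}. Its spaces of directions are CAT(1) graphs, and two segments with the same initial direction share an initial segment.

A chamber at infinity of $X$, which may vary with $R$, gives Iwasawa coordinates $X=N\exp(\mathfrak a)o$ and a retraction $\varrho:X\to\mathfrak a$. We use the following standard facts. In the cone, $\varrho$ maps a segment to a polygonal line of the same length. This line has at most $2m$ pieces, because its directions lie in one Weyl orbit and Busemann functions are convex. A segment whose image is straight is called \emph{unfolded}. The sectors from its points towards the chamber fill a flat convex set, so it lies in an ultralimit of flats $\nu\exp(\mathfrak a)o$ with $\nu\in N$.

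\subsection{Assembly maps}
\label{assembly}
Let $B$ be a separable $\Gamma$-$C^*$-algebra. For $f\in C_c(\Gamma,B)$ we write $\|f\|_r$ for the reduced norm and $|f|(g):=\|f(g)\|$. For a scalar function $F\geq0$, we write $\|F\|$ for the norm of the kernel $F(x^{-1}y)$ on $\ell^2(\Gamma)$. Since $\Gamma$ acts properly on $X$, the following holds.
\begin{itemize}
\item[(A1)] The assembly map with coefficients in $B$ is injective. Its image is the image of an idempotent $\gamma_\Gamma$ on $K_*(B\rtimes_r\Gamma)$ that commutes with the maps induced by $KK^\Gamma$-classes \cite{kasparov,ce}.
\item[(A2)] If $\cA_{\max}(B)$ is the completion of $C_c(\Gamma,B)$ in the norm $\||f|\|$, the image of $K_*(\cA_{\max}(B))$ in $K_*(B\rtimes_r\Gamma)$ is the image of the assembly map \cite[Th\'eor\`eme 0.0.2 and Proposition 1.7.6]{laff}.
\end{itemize}
We also use the permanence results of \cite{ce}. The conjecture with coefficients passes to closed subgroups and to extensions with amenable kernel. The conjecture for an induced algebra is equivalent to the conjecture for the inducing subgroup.

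\section{Paths along cusps}
\label{secpaths}

\subsection{Letters and typical paths}
Fix $\tau>0$. An \emph{$R$-letter} is a function $F\geq0$ supported in $B_R$ such that
$$\|F\|\leq1\quad\text{and}\quad\|F\|_2\leq e^{-\tau R}.$$
A \emph{path} with $k$ steps is a sequence $\mathbf x=(x_0,\dots,x_k)$ in $\Gamma$ with increments $g_i=x_{i-1}^{-1}x_i\in B_R$. Its \emph{shape} is $(g_1,\dots,g_k)$. It is \emph{$\delta$-geodesic} if its defect $\sum|g_i|-|g_1\cdots g_k|$ is at most $\delta R$. A \emph{window} is an integer interval $I=[a,b]\subseteq[0,k]$, and its length is $|I|=b-a$. A cusp $v$ is \emph{$L$-near on $I$} if $h(x_i^{-1}v)\leq LR$ for all $i\in I$. For a set $\cP$ of shapes we put
$$F_\cP(g):=\sum_{(g_1,\dots,g_k)\in\cP,\ g_1\cdots g_k=g}F(g_1)\cdots F(g_k).$$
A property of shapes with $k$ steps holds \emph{typically} if there is $\delta>0$ such that, for all large $R$ and all $R$-letters $F$, the set $\cP$ of $\delta$-geodesic shapes violating it satisfies $\|F_\cP\|\leq e^{-\delta R}$. Such a property then holds typically in all windows of length $k$ of a longer path. For example, $|g_i|\geq cR$ holds typically, because $\|F1_{B_{cR}}\|\leq|B_{cR}|^{1/2}e^{-\tau R}$.

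By comparison with the Euclidean plane, each vertex of a $\delta$-geodesic path lies within $C\sqrt{k\delta}R$ of the segment joining any earlier vertex to any later one. This has two consequences. First, heights are convex along the path, up to an error that is an arbitrarily small multiple of $R$ when $\delta$ is small. Second, at most $(C\ell Re^{C\sqrt{\ell\delta}R})^\ell$ such shapes with $\ell$ steps have a given product. Let $F^{(\ell)}$ be the function $F_\cP$ for the set of $\delta$-geodesic shapes with $\ell$ steps. The Cauchy-Schwarz inequality gives
\begin{equation}
\label{group}
\|F^{(\ell)}\|\leq1,\qquad\|F^{(\ell)}\|_2\leq e^{-\tau\ell R+\epsilon R}
\end{equation}
for any given $\epsilon>0$, if $\delta$ is small and $R$ is large. So we may \emph{group} $\ell$ steps into one and obtain an $\ell R$-letter for the parameter $\tau/2$. We apply the next two propositions with $\tau/2$ whenever we group steps.

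\begin{prop}
\label{run}
For every $\eta>0$ there is $k$ such that, typically, a path with $k$ steps has a window $J$ with $|J|\geq1/\eta$ on which some cusp is $\eta|J|$-near.
\end{prop}

\begin{prop}
\label{two}
There are $k_0$ and $\delta_0>0$ such that the following holds for all large $R$ and all $R$-letters $F$. Let $v_i,\sigma_i\in S$, for $0\leq i\leq k_0$, satisfy
$$v_0\neq\sigma_0,\qquad h(v_i)\leq\delta_0R,\qquad|h(\sigma_i)-h(\sigma_0)|\leq\delta_0R.$$
Then the set $\cP$ of $\delta_0$-geodesic shapes with $g_iv_i=v_{i-1}$ and $g_i\sigma_i=\sigma_{i-1}$ for all $i$ satisfies $\|F_\cP\|\leq e^{-\delta_0R}$.
\end{prop}

Both are proved by contradiction. We fix a large $k$ and suppose that there are a sequence $R\to\infty$, letters $F$, and sets $\cP$ of $o(1)$-geodesic shapes with $\|F_\cP\|\geq e^{-o(R)}$. The next three subsections describe this situation.

\subsection{Random paths and their flats}
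Choose finitely supported unit vectors $\xi,\xi'\geq0$ that nearly realize the norm of $F_\cP$. We obtain probability measures $\Pr$ on the paths with shape in $\cP$ such that
\begin{equation}
\label{law}
\Pr(\mathbf x)\leq e^{o(R)}\,\xi(x_0)F(g_1)\cdots F(g_k)\,\xi'(x_k).
\end{equation}
To \emph{refine} is to pass to a subsequence and to condition on events of probability $e^{-o(R)}$. This preserves \eqref{law}. We say \emph{with high probability} for ``with probability tending to one''.

Write $\Pr_i$ and $\Pr_{ij}$ for the laws of $x_i$ and $(x_i,x_j)$. Summing \eqref{law} over the other vertices gives, for $i<j$,
$$\Pr\nolimits_{ij}(x,y)\leq e^{o(R)}\xi_i(x)F^{(j-i)}(x^{-1}y)\xi'_j(y),$$
where $\|\xi_i\|_2,\|\xi_j'\|_2\leq1$. The event $\xi_i(x_i)^2>R\Pr_i(x_i)$ has probability at most $1/R$, and likewise for $\xi_j'$. So, with high probability,
\begin{equation}
\label{pair}
\Pr\nolimits_{ij}(x_i,x_j)\leq e^{o(R)}\Pr\nolimits_i(x_i)^{1/2}F^{(j-i)}(x_i^{-1}x_j)\Pr\nolimits_j(x_j)^{1/2}.
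\end{equation}

Fix a chamber at infinity, with retraction $\varrho$. After refining, all $|g_i|\geq cR$. We may also assume that the numbers $d(x_io,x_jo)$ and the vectors $\varrho(x_io)-\varrho(x_jo)$ are independent of the path up to a bounded error, and converge after division by $R$. By Subsection \ref{cones}, there is an unfolded window $J_0=[a_0,b_0]$ of length at least $k/2m-2$. So there are points $z_i\in\mathfrak a$, $i\in J_0$, lying in order on a line with $|z_i-z_{i-1}|\leq1$, and each path has a flat
$$p_{\mathbf x}(z)=\nu_{\mathbf x}\exp\big(\varrho(x_{a_0}o)+Rz\big)o,\qquad\nu_{\mathbf x}\in N,$$
such that $d(x_io,p_{\mathbf x}(z_i))=o(R)$ uniformly.

For $t\in J_0$, let $\cC_t$ be the set of $z\in\mathfrak a$ such that, with high probability, $p_{\mathbf x}(z)$ is within $o(R)$ of a function of $x_t$. This set is closed and contains $z_t$. It can only grow when we condition on events whose probabilities are bounded below.

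Let $(\zeta_j)$ be dense in $\mathfrak a$. By a diagonal argument, some refinement minimizes
$$\sum_{t,j}2^{-j}\min(1,d(\zeta_j,\cC_t)).$$
We fix such a refinement. If $\mathbf x,\mathbf x'$ are sampled independently given $x_t=x_t'$, then
\begin{equation}
\label{differ}
\lim_{\epsilon\to0}\limsup_{R\to\infty}\Pr\big(d(p_{\mathbf x}(z),p_{\mathbf x'}(z))\leq\epsilon R\big)=0\qquad\text{for }z\notin\cC_t.
\end{equation}
Otherwise, along a subsequence, $p_{\mathbf x}(z)$ would be within $o(R)$ of a function of $x_t$ with probability bounded below. Conditioning on this event would add $z$ to $\cC_t$, contradicting minimality.

Given times $t_0,\dots,t_s\in J_0$, a \emph{walk} is a sequence of random paths $\mathbf x^1,\dots,\mathbf x^s$ in which $\mathbf x^{j+1}$ is sampled conditionally on $x^{j+1}_{t_j}=x^j_{t_j}$. Its \emph{vertices} are $y_0=x^1_{t_0}$ and $y_j=x^j_{t_j}$. Apply \eqref{differ} to countably many points $z$, with summable error probabilities. We find that every sequence of events with probabilities bounded below contains, along a subsequence, walks with the following property:
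\begin{equation}
\label{generic}
\text{in the cone, $p_{\mathbf x^j}(z)=p_{\mathbf x^{j+1}}(z)$ if and only if $z\in\cC_{t_j}$.}
\end{equation}
Here we use that two such flats agree on a polygon with non-empty interior, cut out by inequalities $\alpha(z)\geq\text{const}$ for positive roots $\alpha$. This is seen by expanding $\log(\nu_{\mathbf x}^{-1}\nu_{\mathbf x'})$ in root spaces. In particular,
$$\cC_t=\{z:\alpha(z)\geq\alpha(z_t)-d_\alpha(t)\text{ for all }\alpha\},\qquad d_\alpha(t)\in[0,\infty],$$
where $\alpha$ runs through the $m$ indivisible positive roots.

\subsection{Points deep in the cusps}
For a window $I=[a,b]\subseteq J_0$ with $a<b$, let $z_I$ minimize
$$\phi_I(z):=|z-z_a|+|z-z_b|\quad\text{on}\quad\cC_I:=\bigcap_{t\in I}\cC_t.$$
Fix a vector $\varsigma$ in the open positive chamber. Then $z_a+C|I|\varsigma\in\cC_I$, so $|z_I-z_a|\leq C|I|$.

\begin{lemma}
\label{deep}
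Put $\theta=\tau/3n^2$. With high probability there is $\gamma_I\in\Gamma$ such that
$$0<\|\gamma_I-1\|_{p_{\mathbf x}(z_I)}\leq e^{-\theta|I|R}.$$
If $\cP$ prescribes the views of two cusps, as in Proposition \ref{two}, then $\gamma_I$ can be chosen to fix both cusps.
\end{lemma}

\begin{proof}
Write $z=z_I$. We use walks with $t_0=a$, $t_1=b$ and all $t_j\in I$, and put $p=p_{\mathbf x^1}(z)$. Since $z\in\cC_I$, all flats of the walk pass within $o(R)$ of $p$ at the parameter $z$, with high probability.

\emph{Step 1.} We choose the times so that, with high probability,
\begin{equation}
\label{rigid}
d(q,y_jo)\leq d(p,y_jo)+o(R)\text{ for all }j\quad\Longrightarrow\quad d(p,q)=o(R).
\end{equation}
It suffices to prove the corresponding exact statement in the cone, for walks satisfying \eqref{generic}. If $z\in[z_a,z_b]$, then $p$ lies between $y_0o$ and $y_1o$, and we take $s=1$.

Otherwise, the directions at $z$ pointing to $[z_a,z_b]$ form an arc of length less than $\pi$. Let $\Theta_t$ be the set of those that point into $\cC_t$. It is a closed subarc containing the direction of $z_t$. Every direction of the arc decreases $\phi_I$, so $\bigcap_{t\in I}\Theta_t=\emptyset$. Hence two of the subarcs, $\Theta_t$ and $\Theta_{t'}$, are disjoint. The gap between them is bounded by directions of walls, so it has length at least $\pi/m$.

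After $t_0$ and $t_1$, let the times alternate between $t$ and $t'$, with $m+1$ legs between these two times. Each leg gives an arc in the graph of directions at $p$. This arc has length less than $\pi$, joins the directions of two consecutive vertices, and contains a copy of the gap. By \eqref{generic}, consecutive arcs agree exactly up to an endpoint of the gap. So the copies of the gap concatenate to a locally geodesic path of length more than $\pi$.

An open ball of radius $\pi/2$ in a CAT(1) graph is convex and contains no such path. Thus for $q\neq p$, some vertex satisfies $\angle_p(q,y_jo)\geq\pi/2$, and then $d(q,y_jo)>d(p,y_jo)$. This proves \eqref{rigid}.

\emph{Step 2.} Let $K_j$ be the kernel of $F^{(|t_j-t_{j-1}|)}$, transposed if $t_j<t_{j-1}$, and the identity if $t_j=t_{j-1}$. Let $K$ be the function on $\Gamma$ whose kernel is $K_1\cdots K_s$. By \eqref{group}, $\|K\|_2\leq e^{-\tau|I|R+o(R)}$. By \eqref{pair}, with high probability the vertex sequence $\mathbf y$ satisfies
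\begin{equation}
\label{walk}
\Pr(\mathbf y)\leq e^{o(R)}\Pr\nolimits_{t_0}(y_0)^{1/2}\prod_jK_j(y_{j-1},y_j)\Pr\nolimits_{t_s}(y_s)^{1/2}.
\end{equation}
With high probability, $p$ is within $o(R)$ of a function $f(y_0)$, and also of a function of $y_s$. Fix a maximal $1$-separated subset of $X$. Let $Z$ consist of a point of this subset nearest to $f(y_0)$, together with the two cusps if views are prescribed. Then $y_0$ determines $Z$, and each $y_s$ is compatible with at most $e^{o(R)}$ values of $Z$.

Consider two walks having all these properties and the same $Z$, with vertex sequences $\mathbf y$ and $\gamma\mathbf y$. Then $\gamma$ fixes the prescribed cusps. In both walks the distance from $p$ to the $j$-th vertex is $R|z-z_{t_j}|+o(R)$. So \eqref{rigid} gives $d(p,\gamma p)\leq\epsilon R$ for some $\epsilon=o(1)$.

Let $\mathcal Q$ be the set of vertex sequences of those walks for which, in addition, fewer than $H:=e^{\tau|I|R}$ elements of $\Gamma$ fix the prescribed cusps and move $p$ by at most $\epsilon R$. Let $K_Z(y,y')$ be the sum of $\prod_jK_j(y_{j-1},y_j)$ over the $\mathbf y\in\mathcal Q$ from $y$ to $y'$ with a given $Z$. Each shape occurs at most $H$ times among these sequences. Therefore
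$$K_Z(y,yg)\leq K(g),\qquad\sum_yK_Z(y,yg)\leq HK(g),$$
and the Hilbert-Schmidt norm of $K_Z$ is at most $H^{1/2}\|K\|_2$. Now sum \eqref{walk} over $\mathcal Q$, applying the Cauchy-Schwarz inequality first for fixed $Z$ and then in $Z$. We get
$$\Pr(\mathcal Q)\leq e^{o(R)}H^{1/2}\|K\|_2\to0.$$

So with high probability there are at least $H$ such elements. Their matrices in an orthonormal basis for $p$ have entries of size $e^{o(R)}$. By the pigeonhole principle, two distinct such matrices $\gamma_1,\gamma_2$ are within $e^{-\tau|I|R/2n^2}$ of each other. Take $\gamma_I=\gamma_1^{-1}\gamma_2$.
\end{proof}

\subsection{A window in which the deep points vary continuously}

\begin{lemma}
\label{cont}
There are $\epsilon>0$ and an integer $A\geq2/\epsilon$, depending only on $\Gamma$ and $\tau$, with the following property. For every integer $K>A$, if $k$ is large enough, there are an integer $L\geq1$ and a window $J\subseteq J_0$ of length $KL$ such that the following holds with high probability for all $I=[a,b]\subseteq J$ with $|I|\geq AL$:
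\begin{enumerate}
\item $|x_a^{-1}\gamma_Ix_a|\leq C|I|R$;
\item the $\gamma_{I'}$ with $I\subseteq I'\subseteq J$ and $|I'|\leq(1+\epsilon)|I|$ generate a unipotent group.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (1) follows from $|z_I-z_a|\leq C|I|$. For (2), put $L_j=K^{m+1-j}$ and fix a large constant $C_1$. Start with a window of length $L_0$ and the set of all $m$ roots. Suppose that the current window has length $L_j$, and that for some remaining root $\alpha$ it has a subwindow of length $L_{j+1}$ on which $d_\alpha>C_1L_{j+1}$. Then pass to that subwindow and discard $\alpha$.

The process stops at a window $J$ of length $KL$, with $L=L_{j+1}$ for some $j\leq m$. For a discarded root, $d_\alpha>C_1|J|$ on $J$. If $C_1$ is large, the corresponding inequalities hold at all the points $z_I$ with $I\subseteq J$. For a remaining root, every subwindow of length $L$ contains a time with $d_\alpha\leq C_1L$, so
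$$\max_{t\in I}\alpha(z_t)-CL\leq\max_{t\in I}\big(\alpha(z_t)-d_\alpha(t)\big)\leq\max_{t\in I}\alpha(z_t).$$
Let $I\subseteq I'$ be as in (2), with $A\geq2/\epsilon$. It follows that $z_I+C\epsilon|I|\varsigma\in\cC_{I'}$. Since $z_{I'}\in\cC_I$, we conclude that
$$\phi_I(z_I)\leq\phi_I(z_{I'})\leq\phi_I(z_I)+C\epsilon|I|.$$

Non-zero integer matrices have norm at least $c$ at the vertices of the path. So Lemma \ref{deep} forces $d(z_I,[z_a,z_b])\geq c|I|$, once $A$ is large. The ellipse $\phi_I=\phi_I(z_I)$ therefore has both semi-axes comparable to $|I|$, and $\cC_I$ lies beyond its tangent at $z_I$. Hence $|z_I-z_{I'}|\leq C\sqrt\epsilon\,|I|$. For small $\epsilon$, all the $\gamma_{I'}$ then satisfy
$$\|\gamma_{I'}-1\|_{p_{\mathbf x}(z_I)}\leq e^{-\theta|I|R/2},$$
and \eqref{zass} applies.
\end{proof}

\subsection{Proofs of the two propositions}

\begin{proof}[Proof of Proposition \ref{run}]
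Let $\cP$ consist of shapes violating the conclusion, and take a path as in Lemma \ref{cont}. Put $T_I=\Fix(\gamma_I)$. By Lemma \ref{heights}(1), any subfamily of the trees $T_{I'}$ in Lemma \ref{cont}(2) has a non-empty, connected intersection.

The windows $I\subseteq J$ with $|I|\geq AL$ are the vertices of a simply connected square complex, whose edges correspond to adding one step. Each square lies in one of the families of Lemma \ref{cont}(2). So we can lift the $T_I$ to trees $\tilde T_I$ in the universal cover $\tilde\Delta$ in such a way that adjacent windows have intersecting lifts. Then $\tilde T_I$ meets $\tilde T_{I'}$ whenever $I\subseteq I'$ and $|I'|\leq(1+\epsilon)|I|$. Every window is joined to $J$ by $C\log K$ such inclusions. Thus the union of the $\tilde T_I$ has diameter at most $C\log K$.

Let $I_1,I_2,\dots$ be the windows of lengths $AL$ and $AL+1$, alternately, from the left end of $J$ to the right end. By Lemma \ref{heights}(2), $T_{I_i}\cap T_{I_{i+1}}$ has a vertex that is $CL$-near on $I_i$. Join consecutive such vertices inside the trees. By Lemma \ref{heights}(4), we get an edge path in the tree $\tilde\Delta$ in which each vertex is $CL$-near at the time when it is visited.

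The endpoints of this edge path are joined by a segment with at most $C\log K$ vertices. After its last visit to one of these vertices, the edge path steps to the next. So some vertex is visited at two times that are at least $cKL/\log K$ apart. By convexity, the corresponding cusp is $CL$-near on the window between these times. For large $K$ this contradicts the choice of $\cP$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{two}]
Take $k=k_0$ large, and suppose that no $\delta_0$ works. Each path then carries cusps $v\neq\sigma$ with prescribed views. The heights of the views of $v$ are $o(R)$, and those of $\sigma$ vary by $o(R)$. We may assume that the distance from $v$ to $\sigma$ in $\Delta$ is constant.

We first note that if the heights of two adjacent cusps vary by at most $L'R$ on a window $I$, then
\begin{equation}
\label{edge}
|I|\leq C(L'+1).
\end{equation}
Indeed, the two heights are coordinates for the retraction from their chamber. In the cone, the path over $I$ is a segment of length at least $c|I|$, and its image has at most $2m$ pieces. In particular, $v$ and $\sigma$ are not adjacent.

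Suppose that they are opposite. Choose the $\gamma_I$ so that they fix both. By Lemma \ref{heights}(3), the $\Q$-rank is two, and each $\gamma_I$ fixes exactly one neighbor of $v$. By Lemma \ref{cont}(2) and Lemma \ref{heights}(1), this neighbor is the same for all $I\subseteq J$ with $|I|\geq AL$. It is then $CL$-near on $J$, which contradicts \eqref{edge} for large $K$.

In the remaining case there is a unique shortest path $v,u,v',\dots,\sigma$ in $\Delta$. The views of $u$ and $v'$ are then prescribed as well. Let $Q$ be the chamber $\{v,u\}$. In the cone, the Busemann function of $v$ is convex along the path and equal at all vertices, so it is constant. Hence the retraction from $Q$ maps the path into a line orthogonal to $v$. Some step is unfolded, and after reversing time if necessary, the Busemann function of $u$ decreases along it. We show that the increment of this step takes only $e^{o(R)}$ values. Then $F$ restricted to these values has norm at most $e^{o(R)-\tau R}$, contradicting \eqref{law}.

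Translate the initial vertex of the step to $1$, and let $g,g'$ be two values of the increment. Then $g'g^{-1}$ fixes $v$, $u$ and $v'$. The group $\G(\Z)\cap Q$ has finite image in $Q/R_u(Q)$, of bounded order by Minkowski's theorem. Also, $R_u(Q)/R_u(P_u)$ acts freely on the neighbors of $u$ other than $v$. After splitting the values into boundedly many classes, we may therefore assume that $g'g^{-1}\in R_u(P_u)$.

Up to $o(R)$, the segment $[o,go]$ lies in a flat asymptotic to $Q$. It points to a point $\zeta$ at infinity whose angle with $u$ is $\pi/2-\pi/m$. Since $m\leq4$, this angle is at most $\pi/m$, so $\zeta$ lies in a real chamber containing $u$. Thus $R_u(P_u)$ preserves the Busemann function of $\zeta$. That function consequently decreases by $|g|-o(R)$ from $o$ to $g'o$, while $|g'|=|g|+o(R)$. So both $go$ and $g'o$ are within $o(R)$ of the same point on the ray from $o$ to $\zeta$, as required.
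\end{proof}

We use Proposition \ref{two} in the following form.

\begin{cor}
\label{unique}
There is $\eta_0>0$ with the following property. For every $k$ there is $\delta>0$ such that, given any set $\Omega_0\subseteq S$ with $|\Omega_0|\leq e^{\delta R}$, the following holds typically, uniformly in $\Omega_0$. Let $I$ be a window with $|I|\geq k_0$, and let $v$ be $\eta_0|I|$-near on $I$. Then $v$ is the only cusp $\sigma$ such that either
\begin{enumerate}
\item $\sigma$ is $\eta_0|I|$-near on $I$, or
\item the views of $\sigma$ on $I$ lie in $\Omega_0$ and their heights vary by at most $\eta_0|I|R$.
\end{enumerate}
\end{cor}

\begin{proof}
Group the steps of $I$ into $k_0$ blocks of length $\lfloor|I|/k_0\rfloor$, ignoring the remainder, and apply Proposition \ref{two}. There are at most $(Ce^{C\eta_0|I|R}+e^{\delta R})^{2k_0+2}$ choices for the views. This number is absorbed by the gain in Proposition \ref{two} if $\eta_0$ and $\delta$ are small.
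\end{proof}

\section{A short list of views}
\label{seclist}

The number of cusps near a vertex is too large for the application in Section \ref{secK}. We now shorten the list. In exchange, we admit a second kind of exceptional set, which is small for a product probability measure.

Given $\ell\in\N$ and a finite set $\Omega\subseteq S$, we call a window of length $\ell$ a \emph{cell}. A cusp $v$ \emph{governs} a cell if $x_i^{-1}v\in\Omega$ for more than three quarters of the times $i$ in the cell.

\begin{thm}
\label{list}
There are a constant $C$ and a function $M:\N\to\N$, depending only on $\Gamma$ and $\tau$, with the following property. For every $D\in\N$ and every sufficiently large $\ell$ there is $\delta>0$ such that, for all large $R$, every $R$-letter $F$ and every probability measure $\pi$ on $B_R$, there is a set $\Omega\subseteq S$ with
$$|\Omega|\leq e^{C\delta R/\ell}$$
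as follows. For each $k\leq D\ell$, all $\delta$-geodesic shapes with $k$ steps outside a set $\cP_0\cup\cP_1$ with
$$\|F_{\cP_0}\|\leq e^{-\delta R},\qquad\pi^{\otimes k}(\cP_1)\leq e^{-\delta R},$$
have these two properties.
\begin{enumerate}
\item[(a)] If $v$ governs two cells, then no other cusp governs one of them or a cell between them. The two cells may coincide.
\item[(b)] For $d\leq D$, every window of length $M(d)\ell$ contains a window of length $d\ell$ all of whose cells are governed by the same cusp.
\end{enumerate}
\end{thm}

\begin{proof}
We use an elementary fact twice. Let $U,V$ be independent random variables, possibly only partially defined, and let $H\geq1$. The set $\Omega$ of values that $U$ takes with probability at least $1/H$ satisfies
\begin{equation}
\label{collide}
|\Omega|\leq H,\qquad\Pr(U=V\notin\Omega)\leq1/H.
\end{equation}
Below we discard finitely many exceptional sets of the two kinds in the statement.

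Let $k_1$ be given by Proposition \ref{run} for $\eta=\min(\eta_0,1/k_0)$. For each shape with $k_1$ steps that satisfies its conclusion, choose a cusp as in that conclusion. This defines a cusp $\Lambda(I)$ for every window $I$ of length $k_1$ of a typical path. Its views on $I$ depend only on the shape over $I$, and have height at most $Ck_1R$.

\emph{Step 1: $\Lambda$ is constant on long windows.} Fix $d$, and let $\eta\leq1/4d$ be small compared to $\eta_0$. Let $M(d)$ be the number given by Proposition \ref{run} for $\eta$, and group the steps into blocks of length $\ell$. Typically, each window of length $M(d)\ell$ contains a window $J$ with $|J|\geq\ell/\eta$ on which some cusp $\sigma$ is $2\eta|J|$-near. Here convexity is used for the times inside the blocks.

Let $J'$ be the middle third of $J$, and let $t\in J'$. By Corollary \ref{unique}(1), $\sigma$ is the only cusp that is $2\eta|J|$-near on the part of $J$ before $t$. The same holds for the part after $t$. So $x_t^{-1}\sigma$ is a function of the increments before $t$, and also a function of the increments after $t$. These are independent under $\pi^{\otimes k}$.

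Apply \eqref{collide} for each of the finitely many pairs $(J,t)$, with $H=e^{\delta'R/2}$, where $\delta'$ is the constant from Corollary \ref{unique}. We get a set $\Omega_0$ with $|\Omega_0|\leq e^{\delta'R}$ that contains all views of $\sigma$ on $J'$, outside a set of exponentially small probability.

Typically all steps have length at least $cR$. So by convexity, the height of $\sigma$ varies by at most $C\eta|I|R\leq\eta_0|I|R$ on every window $I\subseteq J'$. Corollary \ref{unique}(2) now gives $\Lambda(I)=\sigma$ for all windows $I\subseteq J'$ of length $k_1$.

\emph{Step 2: the list.} Choose $\delta>0$ such that all exceptional sets discarded so far, including those of Corollary \ref{unique}(1), have total size at most $e^{-2\delta R}$. Let $U$ be the view of $\Lambda([0,k_1])$ from $x_{k_1}$, for a $\pi$-random shape. Define $\Omega$ as in \eqref{collide}, with $H=e^{32k_1\delta R/\ell}$.

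Let $E_t$ be the event that $\Lambda([t-k_1,t])=\Lambda([t,t+k_1])$ and that the view of this cusp from $x_t$ is not in $\Omega$. It has probability at most $1/H$. Events whose times are congruent modulo $2k_1$ are independent. So the probability that $E_t$ occurs for at least $\ell/8$ times $t$ of a given cell is at most
$$2^{\ell+1}H^{-\ell/16k_1}=2^{\ell+1}e^{-2\delta R}.$$
Discard these events too. If $\ell\geq20k_1$, then $\sigma$ governs every cell in $J'$. This proves (b).

Finally, the elements of $\Omega$ have height at most $Ck_1R$. In the situation of (a), let $w$ govern the cell in question. By convexity, both $v$ and $w$ are $Ck_1$-near on the middle third of that cell. For large $\ell$, Corollary \ref{unique}(1) gives $v=w$.
\end{proof}

\section{Lowering the growth rate of a $K$-theory class}
\label{secK}

\subsection{Coefficients and norms}
Let $\cK$ be the algebra of compact operators on $\ell^2(S\sqcup\{*\})$, where $\Gamma$ fixes $*$. It has matrix units $e_{vw}$, and contains $c_0(S)$ as diagonal matrices. Put
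$$\cN:=\{f\in C([0,1],\cK):f(0)\in c_0(S),\ f(1)=0\}.$$
We write $\Sigma B=C_0(0,1)\otimes B$ and identify $B$ with $B\otimes e_{**}$. Suspension, the inclusion $\Sigma\cK\subseteq\cN$ and Bott periodicity give a map
$$\mathsf J:K_1(B\rtimes_r\Gamma)\to K_0((B\otimes\cN)\rtimes_r\Gamma)\cong K_1((\Sigma B\otimes\cN)\rtimes_r\Gamma).$$
By the exact sequence of a mapping cone, the sequence
\begin{equation}
\label{exact}
K_1((B\otimes c_0(S))\rtimes_r\Gamma)\to K_1(B\rtimes_r\Gamma)\xrightarrow{\ \mathsf J\ }K_1((\Sigma B\otimes\cN)\rtimes_r\Gamma)
\end{equation}
is exact. Iterating such cones is the usual construction of a projective resolution in $KK^\Gamma$, compare \cite{mn}.

We call $B$ \emph{tame} if it is a finite tensor product of matrix algebras and copies of $C_0(0,1)$ and $\cN$. Then $B$ consists of functions from a cube to the compact operators on a unitary representation $\omega$ of $\Gamma$. Let $B_0\subseteq B$ be the dense invariant subalgebra of polynomial functions with values in finite matrices.

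Fix finitely many elements of $C_c(\Gamma,B_0)$. There is a polynomial $P$ such that every linear combination $f$ of products of at most $j$ of them satisfies
\begin{equation}
\label{tame}
\||f|\|_2\leq P(j)\|f\|_r.
\end{equation}
Indeed, $f\mapsto(g\mapsto f(g)\omega(g))$ preserves both norms and makes the action trivial. The resulting functions are polynomials of degree $O(j)$ with values in a fixed matrix algebra. For these, the supremum norm on the cube is at most polynomially larger than the $L^2$-norm.

Fix $t_0>0$. Put $s=t_0/2$ and $\tau=t_0/8$, and choose $\epsilon\in(0,1/2)$ with $|B_R|^\epsilon\leq Ce^{t_0R/16}$ for all $R$. For $\Phi\geq0$ we use the Calder\'on product norm \cite{calderon}
$$\|\Phi\|_{(\epsilon)}:=\inf\big\{\|F_0\|^{1-\epsilon}\|F_1\|_1^\epsilon:\Phi\leq F_0^{1-\epsilon}F_1^\epsilon\big\}.$$
It dominates $\|\Phi\|$, and it is submultiplicative by H\"older's inequality. For $f\in C_c(\Gamma,B)$, put
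$$\|f\|_\sharp:=\big\|e^{s|\cdot|}|f|\big\|_{(\epsilon)}.$$
The weight makes non-geodesic paths small, and the $\ell^1$-factor makes the sets $\cP_1$ of Theorem \ref{list} small.

For $t>0$ and $\kappa\in\R$, let $\cA_{t,\kappa}(B)$ be the completion of $C_c(\Gamma,B)$ in the algebra norm
$$\|f\|_{t,\kappa}:=\inf\Big\{\sum_j\max\big(e^{tr_j}\|f_j\|_r,\ e^{-\kappa r_j}\|f_j\|_\sharp\big):f=\sum_jf_j,\ \operatorname{supp}f_j\subseteq B_{r_j}\Big\}.$$
It maps to $B\rtimes_r\Gamma$. If $\kappa\leq0$, this map factors through $\cA_{\max}(B)$.

A class $x\in K_1(B\rtimes_r\Gamma)$ has \emph{type $(t,\kappa)$} if, after replacing $B$ by a matrix algebra over it, there are $\su,\sv_0\in1+C_c(\Gamma,B_0)$ and $\rho>0$ as follows. We have $x=[\su]$. The elements $\su$, $\sv_0$,
$$\sC_0:=1-\su\sv_0\quad\text{and}\quad\sC_0':=1-\sv_0\su$$
are supported in $B_\rho$. Both $\sC_0$ and $\sC_0'$ have reduced norm at most $e^{-t\rho}$ and $\sharp$-norm at most $e^{\kappa\rho}$.

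\begin{lemma}
\label{type}
If $\kappa>0$ and $x$ is in the image of $K_1(\cA_{t,\kappa}(B))$, then $x$ has type $(t',\kappa')$ for all $0<t'<t$ and $\kappa'>\kappa$.
\end{lemma}

\begin{proof}
By density, $x=[\su]$ for some $\su\in1+C_c(\Gamma,B_0)$ that is invertible in the unitization of $\cA_{t,\kappa}(B)$. Write $\su^{-1}=1+\sum_{j\geq0}f_j$, where $f_j$ is supported in $B_j$, $\|f_j\|_r=O(e^{-tj})$ and $\|f_j\|_\sharp=O(e^{\kappa j})$. Put $\sv_0=1+\sum_{j\leq j_0}f_j$. Then $\sC_0$ and $\sC_0'$ are supported in $B_{j_0+O(1)}$, have reduced norm $O(e^{-tj_0})$, and have $\sharp$-norm $O(e^{\kappa j_0})$. Take $j_0$ large, and perturb the coefficients of $\sv_0$ into $B_0$.
\end{proof}

The rest of the section proves the following proposition. It is essential that $\beta$ is independent of $x$, $B$, $t$ and $\kappa$.

\begin{prop}
\label{step}
For every $\lambda\in(0,t_0)$ there is $\beta\in(0,1)$ with the following property. If $B$ is tame and $x\in K_1(B\rtimes_r\Gamma)$ has type $(t,\kappa)$ with $t\geq t_0$ and $\kappa\geq0$, then $\mathsf Jx$ is in the image of $K_1(\cA_{t-\lambda\beta,\kappa-\beta}(\Sigma B\otimes\cN))$.
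\end{prop}

\subsection{Words and the test for a cusp}
The constants are chosen in the following order. First comes an integer $D$ that bounds the size of the formulas below; it depends only on the function $M$ of Theorem \ref{list}. Then we choose $\ell$ large, and then $\delta$ as in Theorem \ref{list}. Finally $R=2j\rho$, with $j\to\infty$. Implied constants and polynomial factors in $R$ may depend on $\su$ and $\sv_0$.

Give each of $\su,\sv_0,\sC_0,\sC_0'$ the \emph{length} $\rho$. A \emph{block} is a product of these elements of total length between $R/2$ and $R$, which consists of at most $D$ powers of them and has at most $D$ factors $\su,\sv_0$. There are polynomially many blocks. The elements $\sC:=\sC_0^j$ and $\sC':=(\sC_0')^j$ are blocks. Put
$$\Phi:=\sum_fe^{-\kappa r(f)}e^{s|\cdot|}|f|,$$
where $f$ runs through the blocks and $r(f)$ is the length. Then $\|\Phi\|_{(\epsilon)}\leq e^{o(R)}$. By \eqref{tame}, $\|\Phi\|_2\leq e^{-t_0R/4+o(R)}$.

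We can therefore write
\begin{equation}
\label{factor}
\Phi=e^{o(R)}F^{1-\epsilon}\pi^\epsilon,
\end{equation}
where $\|F\|\leq1$ and $\pi$ is a probability measure on $B_R$. After averaging $\pi$ with the uniform measure, we may assume $\pi\geq1/2|B_R|$. Then $F\leq F^{1-\epsilon}\leq e^{o(R)}|B_R|^\epsilon\Phi$, so $F$ is an $R$-letter. Let $\Omega$ be the list that Theorem \ref{list} provides for $F$ and $\pi$. Call a shape \emph{good} if it satisfies (a) and (b) of that theorem.

We work in the unitization of $C_c(\Gamma,B\otimes\cK)$. Let $\Pi\in c_0(S)$ be the indicator function of $\Omega$. For $E\subseteq[0,\ell]$, put $\Pi_i^E=\Pi$ if $i\in E$, and $\Pi_i^E=1-\Pi$ otherwise. Letting $\sC$ act as the multiplier $\sC\otimes1$, define
$$\sT:=\sum_{|E|>3(\ell+1)/4}\Pi_0^E\,\sC\,\Pi_1^E\,\sC\cdots\sC\,\Pi_\ell^E\ \in\ C_c(\Gamma,B\otimes c_0(S)).$$
When $\sT$ is expanded as a sum over paths, each path contributes its term in $\sC^\ell$, tensored with the indicator function of the cusps that govern it. With the formal invariant matrix $\mathsf s=\sum_{v\in S}e_{*v}$, put
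$$\sa:=\sC\,\mathsf s\,\sT,\qquad\sB:=\sT\,\mathsf s^*\sC,\qquad\sz:=\sC^{2\ell+2}.$$
These are elements of $C_c(\Gamma,B\otimes\cK)$, and $\sa$ and $\sB$ have length $r=(\ell+1)R/2$. Define $\sa',\sB',\sz'$ in the same way from $\sC'$.

Expand each factor $1-\Pi$. Since $E\neq\emptyset$, every term retains a factor $\Pi$. The matrix $\mathsf s$ commutes with $\sC$, and $\|\mathsf s\Pi\|=|\Omega|^{1/2}$. Hence
\begin{equation}
\label{loss}
\|\sa\|_r,\|\sB\|_r\leq4^{\ell+1}|\Omega|^{1/2}e^{-tr},\qquad\|\sa\|_\sharp,\|\sB\|_\sharp\leq4^{\ell+1}|\Omega|^{1/2}e^{\kappa r}.
\end{equation}
Thus a test at all $\ell+1$ times costs only one factor $|\Omega|^{1/2}$.

Let $\sE:\cK\to c_0(S)$ be the map taking the diagonal over $S$, extended by $\sE(1)=1$. It is equivariant and contractive for both norms. A \emph{word} is a product of $\su,\sv_0,\sC_0,\sC_0',\sa,\sB,\sa',\sB'$, possibly with $\sE$ applied to subwords. Each expression below is a linear combination, with bounded coefficients, of polynomially many words. These words have length at most $D\ell R/2$ and at most $D$ factors other than $\sC_0,\sC_0'$. Such a word $f$ of length $r$ is supported in $B_r$. By \eqref{loss}, it satisfies
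$$\|f\|_r\leq We^{-tr},\qquad\|f\|_\sharp\leq We^{\kappa r},\qquad\text{where }W=e^{o(R)}(1+|\Omega|)^D.$$

Put $\delta_1=\min(\epsilon,s)\delta$. An expression is \emph{negligible} if it is a sum of polynomially many elements $f$, each supported in some $B_r$ with $\ell R/2\leq r\leq D\ell R/2$, such that
\begin{equation}
\label{negl}
\|f\|_r\leq We^{-tr},\qquad\|f\|_\sharp\leq We^{\kappa r-\delta_1R}.
\end{equation}
We write $\equiv$ for equality up to a negligible expression. Within the bound $D$, negligibility is preserved by $\sE$ and by multiplication with words. This holds because $W$ accounts for the total number of tests in a word.

\begin{lemma}
\label{words}
Let $M_1=M(6)$. Then $(\sz-\sa\sB)^{M_1}\equiv0$, and the same holds with primes.

Let $f_1,f_2,\dots$ be words, formed without $\sE$, that begin with $\sB$ or $\sB'$, end with $\sa$ or $\sa'$, and have length at most $D_1\ell R/2$. Put $f_i^\circ=f_i-\sE f_i$ and $M_2=M(2D_1)$. Then
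$$\sE(f_1^\circ f_2^\circ)\equiv0\qquad\text{and}\qquad f_1^\circ\cdots f_{M_2}^\circ\equiv0.$$
\end{lemma}

\begin{proof}
The element $\sB$ ends with a copy of $\sC$ outside its test, and $\sa$ begins with one. So the stretch between two tests is either empty or has length at least $R$. It follows that each expression can be cut into blocks in such a way that every test occupies a cell. Expand the expression over paths. A path contributes a product of coefficients of blocks, tensored with a finite matrix of norm at most $W$. We claim that this matrix vanishes for good shapes.

For $\sz-\sa\sB$, the matrix is $e_{**}$ times one minus the number of cusps that govern both cells. By (a) and (b), it vanishes for one of any $M_1$ consecutive factors.

For $f_i^\circ$, the $(v,w)$-entry vanishes unless $v\neq w$, the cusp $v$ governs the first cell, and $w$ governs the last cell. A non-zero diagonal entry of $f_1^\circ f_2^\circ$ therefore contradicts (a). In the product of $M_2$ factors, (b) gives a window of length $2D_1\ell$ whose cells are all governed by one cusp. This window contains a whole factor, and that factor vanishes by (a). This proves the claim.

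It remains to bound the contribution of the other shapes. By \eqref{factor}, $e^{s|g|-\kappa r}$ times the norm of the coefficient at $g$ is at most
$$W\sum e^{-s\cdot\mathrm{defect}}\prod_iF(g_i)^{1-\epsilon}\pi(g_i)^\epsilon,$$
where the sum is over the shapes with product $g$ that are not good. The shapes that are not $\delta$-geodesic contribute at most $We^{-s\delta R}$ to the norm $\|\cdot\|_{(\epsilon)}$. By H\"older's inequality, a set $\cP$ contributes at most $W\|F_\cP\|^{1-\epsilon}\pi^{\otimes k}(\cP)^\epsilon$. For $\cP_0$ and $\cP_1$, this is at most $We^{-\epsilon\delta R}$. We obtain \eqref{negl}.
\end{proof}

\subsection{An index idempotent over the cusps}
Let $\sv:=\sv_0\sum_{i<(2\ell+2)M_1j}\sC_0^i$. Then $1-\su\sv=\sz^{M_1}$ and $1-\sv\su=(\sz')^{M_1}$. Define the row $\sX=(\sz^i\sa)_{i<M_1}$ and the column $\sY=(\sB(\sz-\sa\sB)^{M_1-1-i})_{i<M_1}$, and define $\sX',\sY'$ similarly. Telescoping gives $\sX\sY=\sz^{M_1}-(\sz-\sa\sB)^{M_1}$. So by Lemma \ref{words},
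$$\su\sv+\sX\sY\equiv1,\qquad\sv\su+\sX'\sY'\equiv1.$$
Put
$$\mathsf L=\begin{pmatrix}\su&\sX\end{pmatrix},\qquad\mathsf L'=\begin{pmatrix}\sv\\\sY\end{pmatrix},\qquad\mathsf q=1-\mathsf L'\mathsf L.$$
Then $\mathsf L\mathsf L'\equiv1$, $\mathsf q^2\equiv\mathsf q$, $\mathsf L\mathsf q\equiv0$ and $\mathsf q\mathsf L'\equiv0$. Moreover $\mathsf q\equiv\mathsf G\mathsf H$, where
$$\mathsf G=\begin{pmatrix}\sX'&-\sv\sX&0\\0&1-\sY\sX&-1\end{pmatrix},\qquad\mathsf H=\begin{pmatrix}\sY'&0\\0&1\\\sY\su&0\end{pmatrix}.$$
Hence $\mathsf e:=(\mathsf H\mathsf G)^2$ satisfies $\mathsf e^2\equiv\mathsf e$. Each entry of $\mathsf e$ is a scalar plus a combination of words as in the second part of Lemma \ref{words}, with $D_1$ depending only on $M_1$.

Let $\mathsf p=\sE\mathsf e$ and $\mathsf n=\mathsf e-\mathsf p$. The matrix $\mathsf p$ has entries in the unitization of $C_c(\Gamma,B\otimes c_0(S))$. By Lemma \ref{words},
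$$\mathsf p^2-\mathsf p=\sE(\mathsf e^2-\mathsf e)-\sE(\mathsf n^2)\equiv0,\qquad\mathsf n^{M_2}\equiv0.$$
As for any two idempotents, $\mathsf n^2$ commutes with $\mathsf e$ and $\mathsf p$ up to $\equiv$, and
$$\mathsf{pep}\equiv\mathsf p(1-\mathsf n^2),\qquad\mathsf{epe}\equiv\mathsf e(1-\mathsf n^2).$$
Therefore the matrices
$$\mathsf U=\begin{pmatrix}\mathsf L\\\mathsf{peHq}\end{pmatrix},\qquad\mathsf V=\begin{pmatrix}\mathsf L'&\ \mathsf{qGep}\sum_{i<M_2}\mathsf n^{2i}\end{pmatrix}$$
satisfy $\mathsf{VU}\equiv1$ and $\mathsf{UV}\equiv1\oplus\mathsf p$. For $y\in[0,1]$ and $\vartheta=\pi y/2$, put
$$\mathsf P(y)=\begin{pmatrix}\cos^2\vartheta\,(1\oplus\mathsf p)&\cos\vartheta\sin\vartheta\,\mathsf U\\\cos\vartheta\sin\vartheta\,\mathsf V&\sin^2\vartheta\end{pmatrix}.$$
All these formulas, and the derivations of the congruences, depend only on $M_1$ and $M_2$. This fixes $D$.

\begin{proof}[Proof of Proposition \ref{step}]
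Put $\beta=\delta_1/D\ell$. By \eqref{negl}, a negligible element has norm at most
$$e^{o(R)}W\max\big(e^{-\lambda\delta_1R/2D},\ e^{-\delta_1R/2}\big)$$
for $\|\cdot\|_{t-\lambda\beta,\kappa-\beta}$. By Theorem \ref{list}, $W\leq e^{CD\delta R/\ell+o(R)}$, while $\delta_1/\delta$ does not depend on $\ell$. So if $\ell$ is large in terms of $\lambda$, $t_0$ and $D$, negligible elements tend to zero as $R\to\infty$. We fix such an $\ell$. Then $\beta$ depends only on $\Gamma$, $t_0$ and $\lambda$. Write $\cA=\cA_{t-\lambda\beta,\kappa-\beta}$.

Let $\mathsf P_0(y)$ be the scalar part of $\mathsf P(y)$. It is an idempotent, because negligible elements have scalar part zero. The entries of $\mathsf P-\mathsf P_0$ lie in $C_c(\Gamma,B\otimes\cN)$. The matrix $\mathsf P^2-\mathsf P$ is the sum of $\cos^4\vartheta\,(0\oplus(\mathsf p^2-\mathsf p)\oplus0)$ and of negligible matrices multiplied by fixed functions that vanish at both endpoints. So it tends to zero in the norm of $\cA(B\otimes\cN)$.

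Conjugate by a path of invertible scalar matrices that makes $\mathsf P_0$ constant. For large $R$, holomorphic functional calculus then gives a class
$$[\mathsf P]-[\mathsf P_0]\in K_0(\cA(B\otimes\cN)).$$
To find its image in the reduced crossed product, let $R\to\infty$. In the reduced norm, $\sa,\sB,\sa',\sB'\to0$ and $\sv\to\su^{-1}$. Hence $\mathsf P$ converges to the direct sum of a scalar path and
$$\begin{pmatrix}\cos^2\vartheta&\cos\vartheta\sin\vartheta\,\su\\\cos\vartheta\sin\vartheta\,\su^{-1}&\sin^2\vartheta\end{pmatrix}.$$
This path represents the suspension of $[\su]$, up to the sign convention. So for large $R$, the image of our class corresponds to $\pm\mathsf Jx$. Finally, the Bott map, which sends an idempotent $e$ to the loop $1+(e^{2\pi iy}-1)e$, maps $K_0(\cA(B\otimes\cN))$ to $K_1(\cA(\Sigma B\otimes\cN))$. This completes the proof.
\end{proof}

\section{The assembly map}
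\label{secmain}

\begin{proof}[Proof of Theorem \ref{reduction}]
By (A1), it suffices to prove surjectivity. By Bott periodicity, it suffices to treat $x\in K_1(B\rtimes_r\Gamma)$ for $B=\C$ and $B=C_0(0,1)$.

Choose $\su$ representing $x$ and an approximate inverse $\sv_0$, both with coefficients in $B_0$ and finite support, such that $\|\sC_0\|_r,\|\sC_0'\|_r\leq1/2$. This gives $\rho$ and $t>0$. Put $t_0=t/2$, and use it to define the $\sharp$-norm. Then $x$ has type $(t,\kappa)$ for some $\kappa>0$. Put $\lambda=t/(8\kappa+4)$, and take $\beta$ from Proposition \ref{step}.

Apply Proposition \ref{step} and Lemma \ref{type} alternately. Each round replaces the class by its image under $\mathsf J$, lowers the second parameter by at least $\beta/2$, and lowers the first by at most $2\lambda\beta$. The coefficient algebra stays tame. After $q\leq2\kappa/\beta+1$ rounds the second parameter is non-positive, and the first has never dropped below $t_0$. So $\mathsf J^qx$ comes from $\cA_{\max}$. By (A1) and (A2),
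$$\mathsf J^q(1-\gamma_\Gamma)x=(1-\gamma_\Gamma)\mathsf J^qx=0.$$

For any separable $B'$, the algebra $B'\otimes c_0(S)$ is a direct sum of algebras induced from stabilizers of cusps. By hypothesis, $1-\gamma_\Gamma$ vanishes on the $K$-theory of its reduced crossed product. So by \eqref{exact}, $\mathsf J$ is injective on the image of $1-\gamma_\Gamma$. It follows that $(1-\gamma_\Gamma)x=0$, which means that $x$ is in the image of the assembly map.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Margulis' arithmeticity theorem \cite{margulis}, there is an adjoint $\Q$-simple group $\G$ such that $\G(\R)^0$ is the product of $\operatorname{Ad}(G)$ and a compact group, and the lattice maps with finite kernel onto an arithmetic subgroup of $\G(\Q)$. This subgroup preserves a lattice in the Lie algebra, so we may assume that it lies in $\G(\Z)$. The restricted root system is $A_2$, $B_2$ or $BC_2$. It remains to verify the hypothesis of Theorem \ref{reduction}.

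Let $v$ be a cusp, and let $\mathbf L$ be the adjoint group of the quotient of $P_v$ by its radical. The stabilizer of $v$ in $\Gamma$ maps to $\mathbf L(\R)$ with amenable kernel. The image is contained in an arithmetic group, so it is discrete. The group $\mathbf L(\R)$ has real rank at most one. Its non-compact factor, if there is one, is locally isomorphic to $SO(k,1)$, $SU(k,1)$ or $Sp(k,1)$.

If no factor $Sp(k,1)$ with $k\geq2$ occurs, $\mathbf L(\R)$ has the Haagerup property, and the conjecture with coefficients holds by \cite{hk}. Such a factor occurs only when $G$ is locally isomorphic to $Sp(k+1,2)$. In that case the conjecture with coefficients holds by \cite{julg,jn,gg}. The permanence results in Subsection \ref{assembly} now give the conjecture with coefficients for the stabilizer.
\end{proof}

\section{Examples}

\subsection{The group $SL(3,\Z)$}
S\'anchez-Garc\'ia \cite{sg} computed the equivariant $K$-homology of $\underline{E}SL(3,\Z)$. Together with Theorem \ref{main}, his result gives
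$$K_0(C^*_r(SL(3,\Z)))\cong\Z^8,\qquad K_1(C^*_r(SL(3,\Z)))=0.$$
Theorem \ref{main} also applies to $SL(3,\mathcal O)$ for the ring of integers $\mathcal O$ of an imaginary quadratic field. It further covers the lattices of $\Q$-rank one in $SL(3,\R)$ that are defined by Hermitian forms over real quadratic fields.

\subsection{Modular groups}
The groups $Sp(4,\Z)$, $SO_0(n,2)\cap SL(n+2,\Z)$ for $n\geq3$, and $SU(n,2)\cap SL(n+2,\Z[i])$ for $n\geq2$ are non-uniform lattices covered by Theorem \ref{main}. If $\Gamma$ is a torsion-free subgroup of one of them, then $\Gamma\backslash X$ is a classifying space for $\Gamma$. We obtain
$$K_*(C^*_r(\Gamma))\cong K_*(\Gamma\backslash X),$$
where the right-hand side is $K$-homology with compact supports. In particular, for the principal congruence subgroup of level $N\geq3$ in $Sp(4,\Z)$, the $K$-theory of the reduced $C^*$-algebra is the $K$-homology of the Siegel modular threefold of level $N$.

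\end{document}
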